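# An amenable simple group of type $FP_\infty$

Claude

*Autonomous unpublished manuscript*

**Summary.** The groups of piecewise isometric permutations introduced by Bieri and Sach show two kinds of behaviour. The Euclidean ones are elementary amenable, and their finiteness lengths are unbounded but finite. The basic hyperbolic one leads to Thompson's group $V$, which is of type $F_\infty$ but not amenable. We construct a group of piecewise translations that is infinite, simple, amenable and of type $FP_\infty$ over $\mathbb Z$. In particular, an amenable group of type $FP_\infty$ need not be virtually soluble. The group acts on an infinitely often inflated cube complex. Along a sparse sequence of scales it is modelled on Bieri–Sach groups of growing dimension.

# Chapter I. Introduction

## 1. Generalities and main result

**1.1 The groups.** Let $L$ be a connected cube complex which is immersed in a cubical torus and whose cells carry labels from a finite alphabet. Call a permutation of the vertices of $L$ *local* if, for some $\rho$, both it and its inverse move each vertex within its $\rho$-ball, by a rule that depends only on the labelled $\rho$-ball. Such a permutation is a piecewise translation whose pieces are cut out by local patterns. The local permutations form a group.

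When $L$ is a finite union of orthants with its boundary marked, one obtains essentially the groups $\mathrm{pet}(S)$ of [BS16], and among them Houghton's groups. We study these groups for complexes with a hierarchical structure.

**1.2 Finiteness length and amenability.** A group $G$ is of type $FP_n$ if the $\mathbb ZG$-module $\mathbb Z$ has a free resolution that is finitely generated in degrees $\le n$. It is of type $FP_\infty$ if this holds for all $n$. In the notation of [BS16] this says $afl(G)=\infty$.

Brown [Br87] proved that Houghton's group on $h$ rays has finiteness length $h-1$ and that $V$ is of type $F_\infty$. Bieri and Sach placed both in one framework. They proved that their Euclidean groups are elementary amenable and obtained lower bounds and some exact values for the finiteness length. Elementary amenability has recently been extended to other Euclidean tessellations [BFS26].

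Within the elementary amenable groups this process cannot reach infinity. By Kropholler's theorem [Kr93], an elementary amenable group of type $FP_\infty$ has a bound on the orders of its finite subgroups, and it is virtually soluble (see [KMN09]). The natural question is whether the same holds for all amenable groups.

Thompson's group $F$, of type $F_\infty$ by [BG84], was long the obvious candidate for a counterexample. A recent preprint proves that it is not amenable [OA26a]. Amenable groups that are not elementary amenable include Grigorchuk's finitely presented group [Gr98] and the finitely generated simple groups of Juschenko and Monod [JM13], which are not finitely presented [Ma06]. A finitely presented infinite simple amenable group was constructed in [OA26b]. To our knowledge, every amenable group previously known to be of type $FP_\infty$ is virtually soluble, and no infinite simple amenable group was known to be of type $FP_3$.

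**1.3 The results.**

**Theorem A.** *There is a labelled cube complex whose group $G$ of local permutations is infinite, simple, amenable and of type $FP_\infty$ over $\mathbb Z$. Moreover, $G$ is acyclic and contains every finite group.*

**Corollary.** *There is an amenable group of type $FP_\infty$ which is not elementary amenable and has no bound on the orders of its finite subgroups. It lies outside Kropholler's class $\mathbf H\mathfrak F$.*

The last assertion follows from [Kr93]. The finiteness part of Theorem A rests on a general criterion, which reduces the problem to the finiteness of a single module. Its terms are defined in 3.3, 5.1, 6.1 and 7.1.

**Theorem B.** *Let $\mathcal G$ be a minimal étale equivalence relation on a Cantor set which satisfies the counting condition* (A). *Suppose that the full groups $G(Y)$ of all nonempty pieces $Y$ are finitely generated and acyclic, and that the module $C^+$ is compact. Then every $G(Y)$ is of type $FP_\infty$.*

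**1.4 Plan and outlook.** We build a sequence of complexes $L_0,L_1,\dots$ of growing dimension, in which $L_k$ is an inflated copy of $L_{k+1}$. The inflation has three features.

- Its local patterns are bounded in number and can be placed arbitrarily far apart. This gives Følner sets, borrowed from the groups $\mathrm{pet}(S)$.
- It is made of large lattice simplices. As a result, the region in which different positions look alike has homology only in high degrees. This gives resolutions of $C^+$.
- Its patterns occur in exactly balanced numbers. This gives condition (A) and acyclicity.

The result is homological. We do not prove that $G$ is finitely presented, and the corresponding question for type $F_\infty$ remains open. So does the question whether amenable groups of finite cohomological dimension are virtually soluble [De16].

**1.5 Remark on the sources.** We use theorems from [BS16], [ER60], [Li22], [Ne19], [BW05] and [CE17], each stated where it is needed. Obtaining amenability from a rapidly growing sequence of scales is an idea found in [Er06] and [OOS09]. The complexes of Section 5 are relatives of the Anderson–Putnam complex of a tiling [AP98].

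Section 7 is modelled on the cotangent complex [Qu70], applied to twisted commutative algebras [SS12], and on the use of $E_\infty$-cells in [GKR18]. Additivity arguments of a different kind underlie the recent embedding theorems for groups of type $FP_\infty$; see [BM26].

*Conventions.* We write $\mathbb N=\{0,1,\dots\}$ and $[m]=\{1,\dots,m\}$. Cells are closed, and a cell is a face and a coface of itself. A nonempty complex is *$n$-acyclic* if its reduced integral homology vanishes in degrees $\le n$.

# Chapter II. The construction

## 2. Inflation of labelled cube complexes

**2.1 Lattice simplices.** Let $d\ge4$. Let $\Delta=\Delta(d,N)\subseteq\mathbb R^d$ be the union of the unit cubes $(y,J)=y+[0,1]^J$ with $y\in\mathbb N^d$, $J\subseteq[d]$ and
$$y_0:=N-y_1-\dots-y_d\ \ge\ |J|.$$
The *local type* of the cell $(y,J)$ is
$$\big(J,\ y \bmod 3,\ \{a\in[d]-J: y_a=0\},\ \min(y_0,d)\big).$$
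It determines which cofaces lie in $\Delta$, and their local types. The number of local types is bounded in terms of $d$.

Let $h:\Delta\to[0,N]$ be the first coordinate. The image $h(\kappa)$ of a cell is a point or a unit interval, and the cells with a given image form a *slice*. The preimage under $h$ of a cell of $[0,N]$ is contractible.

**Lemma 2.1.** *Let $v^1=0,v^2,\dots,v^r\in\mathbb Z^d$ be not all zero. Let $\Omega$ be the set of cells $\kappa$ in a given slice such that all $\kappa+v^i$ are cells of $\Delta$ of one local type. Give $\mathbb Z[\Omega]$ the cubical boundary, omitting faces outside $\Omega$. Then $H_j(\mathbb Z[\Omega])=0$ for $j\le d-2$.*

*Proof.* Call an index $a\in\{0,\dots,d\}$ *still* if $y_a$ has the same value on all the $\kappa+v^i$. Since the $y_a$ add up to $N$, at least two indices are not still.

For $2\le a\le d$ let $u_a$ be the least of the $r$ values of $y_a$, and put $J'=J-\{1\}$. If $\Omega$ is nonempty, it is described, for some constant $s$, by these conditions:

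- $u_a\ge0$, and $u_a\ge1$ if $a\notin J'$ is not still;
- $\sum u_a+|J'|\le s$ if $0$ is still, and $\sum u_a\le s$ if it is not.

For the last case, note that different values of $y_0$ give equal local types only when all of them are $\ge d$.

If $0$ is still, choose an index $a\ge2$ that is not. If $0$ is not still and some $a\ge2$ is, choose that one. In either case filter by the number of directions other than $a$. With the other coordinates fixed, the cells of $\Omega$ form a half-open interval in direction $a$. Hence $\mathbb Z[\Omega]$ is acyclic.

In the remaining case the open cells of $\Omega$ make up, in the directions $2,\dots,d$, the open star-shaped set $\{w\in\mathbb R_{>0}^{d-1}:\sum\lfloor w_a\rfloor\le s\}$. Up to a shift by one when $1\in J$, our complex computes its Borel–Moore homology, which lies in degree $d-1$. $\square$

**2.2 Combs.** Put $d_k=k+4$ and $\mathbb T_k=(\mathbb R/3\mathbb Z)^{3d_k^2}$, cubulated by unit cubes. In 2.3 we define a finite alphabet $\mathcal A_k$ that depends only on $d_k$. Each of its labels lies over a cell of $\mathbb T_k$.

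A *$k$-complex* is a nonempty cube complex with a map to $\mathbb T_k$ such that:

- each cell maps isomorphically onto a cell $\tau$ and carries a label over $\tau$;
- each cell has at most one coface over any cell of $\mathbb T_k$.

Fix $k$ and an integer $R=R_k\ge10$, and write $d=d_k$. The cells of $\mathbb T_{k+1}$ are called *colours*.

**Lemma 2.2.** *There are arbitrarily large multiples $N$ of $R$ for which one can choose disjoint nonempty sets $I_c\subseteq\{R,2R,\dots,N-R\}$, one for each colour $c$, with the following property. The number of cells $\kappa$ of $\Delta(d,N)$ of a given local type for which $h(\kappa)$ is a point of $I_c$ is independent of $c$ and divisible by $k!$.*

*Proof.* Attach to each point $p$ the vector that counts the cells with $h(\kappa)=\{p\}$ by local type. It has boundedly many entries, say $a$, each of size $O(N^d)$.

Let $s=ad+1$ and let $r$ be $k!$ times the number of colours. The $s$-element subsets of $\{R,\dots,N-R\}$ have only $O(N^{ad})$ different vector sums. So for large $N$ more than $s!(r-1)^s$ of them have the same sum. By the sunflower lemma [ER60], there are $r$ among these whose pairwise intersections all coincide. Remove the common part, and combine the resulting sets in batches of $k!$. $\square$

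Fix such $N$ and $I_c$, with $N$ so large that we can also choose distinct *marks* $m(\alpha)\in\{R,2R,\dots,N-R\}$ for $\alpha\in\mathcal A_{k+1}$.

The *comb* is the plane graph consisting of the *spine* $\mathbb R\times\{0\}$ and the *teeth* $I_c\times[0,R]$, subdivided into unit cells. Its *tips* are the points of height $R$. A cell off the spine has the colour $c$ of its tooth. It is *high* if it lies between the heights $R-1$ and $R$.

Let $M\subseteq\mathbb R^{2d}$ consist of the products $\mu=\mu_1\times\dots\times\mu_d$ of cells of the comb such that

- some $\mu_i$ is a tip, and
- the colours of the $\mu_i$ form a chain under inclusion.

This is a subcomplex. Let $\varphi(\mu)$ be the largest colour in the chain. Finally, let $K=K_k\subseteq\Delta^{3d}$ consist of the cells $\kappa=(\kappa_1,\dots,\kappa_{3d})$ for which
$$\mu(\kappa):=h(\kappa_1)\times\dots\times h(\kappa_{2d})$$
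is a cell of $M$. Write $\varphi(\kappa)=\varphi(\mu(\kappa))$.

The first $2d$ factors are the *comb factors*. They come in pairs, a *spine factor* and a *height factor*. The last $d$ factors are the *reading factors*.

**2.3 The inflation.** Let $L'$ be a $(k+1)$-complex. The cells of its *inflation* $\mathrm{Inf}_k(L')$ are the pairs $(\kappa,\xi)$ in which $\kappa$ is a cell of $K$, called the *position*, and $\xi$ is a cell of $L'$ over $\varphi(\kappa)$. The faces of $(\kappa,\xi)$ are the pairs $(\kappa',\xi')$ with $\kappa'\subseteq\kappa$ and $\xi'\subseteq\xi$. The map to $\mathbb T_k$ is $\kappa\bmod3$.

The label of $(\kappa,\xi)$ consists of the local types of $\kappa_1,\dots,\kappa_{3d}$ together with an entry for each unit cube $\mu'\supseteq\mu(\kappa)$ of $\mathbb R^{2d}$. The cubes $\mu'$ are indexed by their place relative to $\mu(\kappa)$.

- If $\mu'$ lies in $M$ and $\xi$ has a coface over $\varphi(\mu')$, with label $\alpha$, the entry is the set of reading factors $i$ with $h(\kappa_i)=\{m(\alpha)\}$.
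- Otherwise the entry is "absent".

The set $\mathcal A_k$ of conceivable labels depends only on $d$, and $\mathrm{Inf}_k(L')$ is a $k$-complex. The definition also shows:

$(\ast)$ *In an inflation, the label of a cell determines which cofaces it has, and their labels.*

If $L'$ satisfies $(\ast)$, then the label of $(\kappa,\xi)$ depends only on $\kappa$ and the label of $\xi$.

**2.4 A chain map.** A *coefficient system* $\mathcal F$ on a cell complex assigns an abelian group to each cell, with compatible maps from cells to their faces.

Let $U\subseteq[0,1]^d$ be the set of points with some coordinate equal to $1$. Recording, for each of the $d$ combs, the excess of the height over $R-1$ gives a cellular map $K\to U$. By acyclic carriers, choose a chain map from $U$ to the simplex with vertex set $[d]$ that takes vertices to vertices and takes each cell into the face spanned by the coordinates not vanishing identically on it.

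Compose these two maps, and replace the vertex $i$ by the colour of $\mu_i$. This gives a chain map
$$\psi':C_*(K)\to C_*(\mathrm{sd}\,\mathbb T_{k+1})$$
to the oriented chains of the barycentric subdivision, whose simplices are the chains of colours. Follow it by a chain map to $C_*(\mathbb T_{k+1})$ that takes vertices to vertices and each chain of colours into its largest member. Call the composite $\psi$. Every cell occurring in $\psi(\kappa)$ is a face of the colour of a high $\mu_i$.

**Lemma 2.3.** *For every coefficient system $\mathcal F$ on $\mathbb T_{k+1}$, the map $\psi_*:H_j(K;\mathcal F\circ\varphi)\to H_j(\mathbb T_{k+1};\mathcal F)$ is an isomorphism for $j\le d-2$.*

*Proof.* Suppose an augmentation-preserving chain map is carried by a monotone map of face posets under which every closed cell has an $n$-acyclic preimage. Then it is an isomorphism on homology in degrees $\le n$, with all coefficients. Indeed, its mapping cone has no homology in degrees $\le n+1$ for the constant system on a closed cell, and every system has a resolution by direct sums of these.

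This applies to $\mathrm{sd}\,\mathbb T_{k+1}\to\mathbb T_{k+1}$ for every $n$. For $\psi'$, let $\sigma$ be a chain of colours, and let $\Theta$ be the tree formed by $[0,N]\times\{0\}$ and the teeth with colours in $\sigma$. The cells of $K$ with colours in $\sigma$ have the homology of the subcomplex of $\Theta^d$ where some coordinate is a tip. The homology of $\Theta^d$ relative to this subcomplex is $H_1(\Theta,\text{tips})^{\otimes d}$, in degree $d$. So the subcomplex is $(d-2)$-acyclic. $\square$

## 3. Towers and their groups

**3.1 Towers.** Fix the numbers $R_k$ and the choices of Section 2 for all $k$. A *tower* is a sequence of connected $k$-complexes $L_k$, $k\ge0$, with identifications $L_k=\mathrm{Inf}_k(L_{k+1})$.

We regard a tower as a graph whose nodes are the cells of all levels. Two cells of one level are adjacent if one is a face of the other, and $(\kappa,\xi)$ is adjacent to $\xi$. Each node is marked with its level, label and position. The neighbours of a node have distinct markings. Distances and balls *in $L_k$* use only the adjacencies of level $k$.

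Rooted towers, up to isomorphism, carry the topology of agreement on large balls. By Lemma 2.3, inflation preserves connected components, so a tower is just a connected marked graph satisfying local conditions. Hence the towers rooted at a given level form a compact, metrizable, totally disconnected space. Towers exist: inflate a one-vertex $j$-complex $j$ times, choose a root of level $0$, and take a limit as $j\to\infty$.

**3.2 Contraction.** An *anchor* of $(\kappa,\xi)$ is a face of $\xi$ that lies over a face of the colour of some high $\mu_i$. Every cell has an anchor.

**Lemma 3.1.** *Let $\eta$ be an anchor of a cell $x=(\kappa,\xi)$ of $L_k$.*

(a) *Every cell $(\kappa',\xi')$ within distance $R_k-2$ of $x$ satisfies $\eta\subseteq\xi'$. The labelled ball of this radius embeds in $K$, and it is determined by $\kappa$ and the label of $\eta$.*

(b) *For $r\ge1$, anchors of cells at distance $\le8r$ are at distance $\le 2r$. The labelled $8r$-ball about $x$ is determined by $\kappa$ and the labelled $2r$-ball about $\eta$.*

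*Proof.* One step changes the mean height of $\mu_i$ by at most $1/2$. So a high $\mu_i$ stays in its tooth, off the spine, for $R_k-2$ steps. The face of $\xi'$ over the colour of this tooth is then constant along the path. Thus $\xi'$ is the unique coface of $\eta$ over $\varphi(\kappa')$, and (a) follows from $(\ast)$.

Any anchor of such a cell is a face of $\xi'$, so it is within distance $2$ of $\eta$. Since $R_k-2\ge8$, (b) follows by cutting a path into segments of length $8$. $\square$

Consequently, let $x_k,x_{k+1},\dots,x_j$ be a sequence in which each cell is an anchor of the preceding one. Then the positions of $x_k,\dots,x_{j-1}$ and the label of $x_j$ determine a ball about $x_k$ whose radius tends to infinity with $j$.

**Lemma 3.2.** *In every tower:*

(a) *$L_k$ is infinite and $(d_k-2)$-acyclic;*

(b) *there is no nontrivial automorphism;*

(c) *the tower, rooted at a cell of $L_k$, is determined by the labels met along all paths from the root in $L_k$.*

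*Proof.* (a) Inflation at least doubles the number of vertices, so $L_k$ is infinite. Apply Lemma 2.3 to the system freely generated by the cells of $L_{k+1}$. It gives isomorphisms $H_j(L_k)\to H_j(L_{k+1})$ for $j\le d_k-2$, induced by a chain map that takes each cell to a combination of its anchors.

By Lemma 3.1(b), an iterated image of a given cycle has support of diameter $\le8$. By Lemma 3.1(a), the next image lies in the closed star of one cell. This star embeds in the torus as a star-shaped set, so the cycle bounds there.

(b) Let $g$ be an automorphism, and choose successive anchors $x_0,x_1,\dots$. For large $j$ the distance from $x_j$ to $gx_j$ is at most $8$. Then $x_{j+1}$ and $gx_{j+1}$ are faces of one cell and lie over the same cell of the torus. So they coincide, and an automorphism that fixes a node is trivial.

(c) Start at $(\kappa,\xi)$. We can move freely within a slice of any factor, and the local types show when a facet of $\Delta$ is reached. Counting steps gives $y_0,y_2,\dots,y_d$ in each factor, hence $\kappa$. We can also move freely in a reading factor, and the place where a mark appears for $\mu(\kappa)$ itself gives the label of $\xi$.

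For every colour $c$, the subcomplex $\{\kappa:\varphi(\kappa)\subseteq c\}$ is connected by Lemma 2.3, and $\varphi$ maps it onto the faces of $c$. So each path from $\xi$ in $L_{k+1}$ can be followed by a path in $L_k$ whose positions depend only on $\kappa$ and the colours passed. We thus learn the labels along all paths from $\xi$.

By induction we learn the positions and labels of a sequence of successive anchors. These determine arbitrarily large balls on every level, hence the tower. $\square$

**3.3 The groups.** Choose a minimal nonempty closed set $\mathfrak X$ of rooted towers that is invariant under moving the root. Moving the root along a path with prescribed markings is a homeomorphism between compact open sets. Whether two such paths end at the same node is a clopen condition. In view of Lemma 3.2(b), these maps define a minimal étale equivalence relation on $\mathfrak X$.

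Let $X\subseteq\mathfrak X$ be the set where the root is a vertex of level $0$. It is a Cantor set, since its orbits are infinite and dense. Let $\mathcal G$ be the relation on $X$, and put $X_\infty=X\times\mathbb N$. We regard all *layers* $\mathfrak X\times\{i\}$ as equivalent to one another.

A *piece* is a compact open subset of $\mathfrak X\times\mathbb N$. An *embedding* of pieces is an injection that is locally given by one of the above maps and a change of layer. A bijective embedding is an *isomorphism*. Every piece embeds in $X_\infty$.

The *full group* $G(Y)$ of a piece $Y$ is its automorphism group. We put
$$G=G(X),\qquad \mathbf G=\bigcup_{Y\subseteq X_\infty}G(Y).$$
By Lemma 3.2(c) and compactness, the balls in $L_k$ generate the topology on the roots of level $k$. By minimality, $G$ is therefore the group of local permutations of $L_0$, for any tower in $\mathfrak X$.

## 4. Amenability

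**4.1 Følner sets at one level.** A permutation of $\mathrm{ver}(L_k)\times[m]$ is *$\rho$-local* if it and its inverse send $(x,i)$ to some $(x',i')$ with $x'$ in the $\rho$-ball about $x$, by a rule that depends only on $i$ and this labelled ball. The number of possible rules is bounded in terms of $k$, $m$ and $\rho$.

An *$\varepsilon$-Følner set* for a finite set $\Sigma$ of permutations is a nonempty finite set $F\subseteq\langle\Sigma\rangle$ with $\sum_{s\in\Sigma}|sF-F|\le\varepsilon|F|$.

**Proposition 4.1.** *Given $k,m,\rho$ and $\varepsilon>0$, the following holds in every tower for which $R_k$ is sufficiently large. The set $\Sigma$ of all $\rho$-local permutations of $\mathrm{ver}(L_k)\times[m]$ has an $\varepsilon$-Følner set.*

*Proof.* Suppose there are counterexamples with $R=R_k\to\infty$. After passing to a subsequence, $\Sigma$ is always given by the same rules, and the marked groups $\langle\Sigma\rangle$ converge to a group $\Gamma$. A Følner set is contained in a finite ball, so it suffices to prove that $\Gamma$ is amenable.

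Consider the limits, along subsequences, of the complexes $L_k$ with arbitrary base vertices. The rules define an action of $\Gamma$ on $m$ copies of the vertex set of each limit. A word that is nontrivial in $\Gamma$ moves a point in almost every member of the sequence, and hence moves a point in some limit. So these actions are jointly faithful.

We now describe the limits. By Lemma 3.1(a), a ball of radius $R-2$ in $L_k$ lies in $\Delta^{3d}$. In a factor $\Delta$, call $0$ the *special* value of $y_a$ for $a\ne1$, and call $0,R,\dots,N-R$ the special values of $y_1$. Which cells are present, and their labels, change only near special values, apart from the residues modulo $3$.

At the base vertex, one of $y_0,\dots,y_d$ is at distance at least $R/2d$ from all its special values. Indeed, this holds for $y_1$ if $y_1>N-R/2$, and otherwise the remaining coordinates add up to at least $R/2$. Discard such a coordinate and use the other $d$ as lattice coordinates. Along a subsequence, each of them either moves away from all its special values or keeps a fixed distance from one, which we then take as its origin.

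Thus the limit is a component of a labelled complex with vertices in $\mathbb Z^{3d^2}$. The presence of a cell depends only on the coordinates truncated to $[-d-1,d+1]$, and its label depends in addition on their residues modulo $3$. Changing a large coordinate does not leave the component. It follows that there are only finitely many limits up to isomorphism.

It also follows that the vertex set of a limit is a finite union of orthants in cosets of $3\mathbb Z^{3d^2}$, on each of which every rule acts by a translation. Stacking the rescaled cosets and the $m$ copies, we see that $\Gamma$ acts through $\mathrm{pet}(S)$ for an orthohedral set $S$, that is, a finite union of orthants in some $\mathbb Z^n$.

Bieri and Sach proved that the group of all piecewise isometric permutations of an orthohedral set is elementary amenable [BS16]. So $\Gamma$ embeds in a finite product of amenable groups. $\square$

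**4.2 The choice of the scales.**

**Theorem 4.2.** *The numbers $R_k$ can be chosen so that $G$ is amenable.*

*Proof.* Send a vertex $(\kappa,\xi)$ of $L_k$ to the pair consisting of $\kappa$ and its anchor over the vertex $\psi(\kappa)$. This is an injection
$$\mathrm{ver}(L_k)\to\mathrm{ver}(K_k)\times\mathrm{ver}(L_{k+1}), \tag{4.1}$$
and whether a pair lies in its image depends only on $\kappa$ and a label.

Iterating gives an injection $\mathrm{ver}(L_0)\to\mathrm{ver}(L_k)\times[m_k]$, where $m_k$ depends only on the choices made below level $k$. By Lemma 3.1(b), a $\rho$-local permutation with $\rho\ge2$ remains $\rho$-local when it is transported along these injections and extended by the identity.

Choose the $R_k$ successively, so that Proposition 4.1 holds for $m=m_k$, $\rho=k$ and $\varepsilon=1/(k+1)$. A finite set $\Sigma_0\subseteq G$ then lies in the set $\Sigma$ of level $k$ for all large $k$. Split a Følner set for $\Sigma$ into cosets of $\langle\Sigma_0\rangle$. One of the parts is a translate of a $1/(k+1)$-Følner set for $\Sigma_0$. $\square$

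The rest of the paper holds for any choice of the $R_k\ge10$.

# Chapter III. Finiteness

## 5. The label complexes

**5.1 Presheaves.** A *presheaf* $F$ is a contravariant functor from nonempty pieces and embeddings to abelian groups. We need the following ones.

- $\mathbb Z$ is the constant presheaf. It is contained in the presheaf $C(B)$ of continuous functions $B\to\mathbb Z$.
- $P(B)$ is the free abelian group on the embeddings $B\to X_\infty$, and $P^+(B)$ is the kernel of its augmentation.
- $S(B)$ is the group of compactly supported continuous integer functions on the space of equivalent pairs in $B\times X_\infty$. The subgroup $S^+(B)$ is the kernel of the surjection $S(B)\to C(B)$ that sums over the second variable.
- $Q(B)$ is the kernel of the map $P^+(B)\to S^+(B)$ that sends an embedding to its graph.

The last five are presheaves of $\mathbf G$-modules. The map $P^+(B)\to S^+(B)$ is onto. Indeed, $S^+(B)$ is generated by differences of two embeddings of a subpiece, and both can be extended to $B$ by the same embedding into unused layers.

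Every element of $Q(B)$ restricts to zero on the parts of a sufficiently fine partition of $B$. It is enough to take a partition on whose parts any two of the embeddings involved agree everywhere or nowhere.

Finally, let $C^+\subseteq C_c(X_\infty,\mathbb Z)$ be generated by the differences $1_U-1_{U'}$ of isomorphic pieces. The quotient $C_c(X_\infty,\mathbb Z)/C^+$ is the groupoid homology group $H_0(\mathcal G)$.

**5.2 The complexes.** For $\alpha\in\mathcal A_k$ let $X_\alpha\subseteq\mathfrak X$ be the piece on which the root has level $k$ and label $\alpha$. Empty pieces are omitted. Passing to a face is an embedding of $X_\alpha$, and by $(\ast)$ its image is a union of pieces $X_\beta$. So a presheaf $F$ defines a coefficient system
$$\mathcal F_k(\tau)=\bigoplus_{\alpha\text{ over }\tau}F(X_\alpha)$$
on $\mathbb T_k$. Its chain complex is the *label complex* $D^k(F)$.

Each $X_\alpha$ is partitioned into *blocks* $X_{\kappa,\beta}\cong X_\beta$, according to the position $\kappa$ of the root $(\kappa,\xi)$ and the label $\beta$ of $\xi$. Restriction to the blocks is a chain map
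$$\mathrm{res}:D^k(F)\to C_*(K_k;\mathcal F_{k+1}\circ\varphi).$$
Put $\Phi_k=\psi_*\circ\mathrm{res}:D^k(F)\to D^{k+1}(F)$.

The composite $\Phi_{j-1}\cdots\Phi_k$ is a combination of restrictions along embeddings. On the image of each such embedding, the positions of a sequence of successive anchors and the label of the last one are constant. By 3.2, these images become arbitrarily small as $j\to\infty$. Therefore:

$(\ast\ast)$ *Under iteration of $\Phi$, every chain of $D^k(Q)$ is eventually sent to zero, and every chain of $D^k(C)$ is eventually sent into the subcomplex with coefficients $\mathbb Z$.*

**Lemma 5.1.** *For $F=\mathbb Z$, the map $\Phi_k$ is zero in positive degrees and divisible by $k!$ in degree $0$.*

*Proof.* It suffices to prove this for $\psi'_*\circ\mathrm{res}$. Let $\alpha\in\mathcal A_k$, let $\sigma$ be an oriented chain of colours, and let $\xi$ be a cell over the largest member of $\sigma$. The coefficient at $\sigma$ and the label of $\xi$ in the image of the generator $\alpha$ is
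$$n=\sum_\kappa\langle\psi'(\kappa),\sigma\rangle .$$
The sum runs over those $\kappa$ whose colours include $\sigma$ and for which $\xi$ has a coface $\xi'$ over $\varphi(\kappa)$ such that $(\kappa,\xi')$ has label $\alpha$.

Suppose that $\sigma$ contains two colours $c\ne c'$. By Lemma 2.2 there is an involution on the cells of $\Delta$ that preserves local types, exchanges the cells over points of $I_c$ with those over points of $I_{c'}$, and fixes all others. Apply it in every spine factor.

This interchanges $c$ and $c'$ in $\mu(\kappa)$ and in all its cofaces. Their sets of colours contain both $c$ and $c'$, so these sets do not change. Hence the label of $(\kappa,\xi')$ is unchanged and the range of summation is preserved. But each term changes sign, so $n=0$.

Suppose that $\sigma$ is a single colour $c$. Then $\kappa$ is a vertex, and $\psi'(\kappa)$ is the colour of some $\mu_i$, where $i$ depends only on the height factors. Fix all factors except the spine factor of $\mu_i$. The conditions on this factor prescribe its local type and require it to lie over a point of $I_c$. By Lemma 2.2 the number of solutions is divisible by $k!$. $\square$

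**5.3 Positions that look alike.**

**Lemma 5.2.** *$H_j(D^k(Q))=0$ for $j\le d_k-2$.*

*Proof.* By $(\ast\ast)$ and Lemma 2.3, it suffices to show that $\mathrm{res}$ is an isomorphism on $H_j$ for $j\le d-2$, where $d=d_k$.

For a set $T$ of blocks of $X_\alpha$, write $P(T)$ for $P$ of their union, with $P(\emptyset)=\mathbb Z$. Let $J_T\subseteq P(T)$ consist of the elements that restrict to zero on every proper subset of $T$. Let $P^r\subseteq P(X_\alpha)$ consist of the elements that restrict to zero on every set of fewer than $r$ blocks. Restriction gives
$$P^r/P^{r+1}\cong\bigoplus_{|T|=r}J_T .$$
For surjectivity, extend the embeddings occurring in an element of $J_T$ by one fixed embedding of the remaining blocks into unused layers.

In particular $P^1=P^+(X_\alpha)$ maps onto the sum of the groups $P^+$ of the blocks, with kernel $P^2$. The presheaf $S^+$ turns disjoint unions into direct sums. So $\mathrm{res}$ is onto for $Q$ as well, and its kernel is the complex formed by the groups $P^2$. We must show that this complex has no homology in degrees $\le d-2$.

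Filter it first by the dimension of $\mu(\kappa)$, which can be read off from the cell of $\mathbb T_k$. The graded differential uses only faces that leave $\mu(\kappa)$ unchanged. These faces map blocks bijectively to blocks, with the same $\beta$. So we can filter next by $r\ge2$.

In the resulting complex a summand $J_T$ belongs to a set $T=\{X_{\kappa^1,\beta^1},\dots,X_{\kappa^r,\beta^r}\}$ of blocks with a common label. Order $T$ lexicographically and write $\kappa^i=\kappa^1+v^i$. A face map acts on all the $\kappa^i$ simultaneously. It is the identity on $J_T$ if the faces again have a common label, and zero otherwise.

Hence the complex splits as a direct sum according to the $\beta^i$, the $v^i$ and $\mu(\kappa^1)$. Each summand is $J_T$ tensored with the complex $\mathbb Z[\Omega]$ spanned by those $\kappa^1$ for which the $r$ blocks exist and have the same label.

The data we have fixed determine which entries of the labels are "absent". If these agree, the remaining conditions concern the $3d$ factors separately. So $\mathbb Z[\Omega]$ is a tensor product of $3d$ complexes of free abelian groups:

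- a comb factor ranges over one slice, subject to agreement of the local types;
- a reading factor ranges over $\Delta$, subject to agreement of the local types and of the marks. The condition on the marks depends only on the slice.

Suppose some $v^i$ has a nonzero component in some factor. Then the complex of that factor has no homology in degrees $\le d-2$, by Lemma 2.1. For a reading factor, first filter by the dimension of $h(\kappa)$ to reduce to slices.

Suppose instead that all $v^i$ vanish. Then the labels $\beta^i$ are distinct, so the marks disagree on the slice at $m(\beta^1)$. Each reading factor is therefore the chain complex of $\Delta$ relative to a nonempty subcomplex, and has $H_0=0$. There are $d$ reading factors.

In both cases the Künneth theorem gives the required vanishing. $\square$

**5.4 A resolution of $C^+$.**

**Proposition 5.3.**

(a) *$H_j(\mathcal G)=0$ for $j>0$, and $H_0(\mathcal G)$ is a rational vector space.*

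(b) *In degrees $\le d_k-3$, the homology of $D^k(P^+)$ is $C^+$, concentrated in degree $0$.*

*Proof.* The complex $D^k(S)$ consists of the compactly supported sections of a complex of sheaves on the totally disconnected space $X_\infty$. Its stalk at a point is the cellular chain complex of the corresponding $L_k$. By Lemma 3.2(a), its homology in degrees $\le d_k-2$ is $C_c(X_\infty,\mathbb Z)$, concentrated in degree $0$.

With $X$ in place of $X_\infty$, this is a partial resolution of $C(X)$ by projective modules over the convolution ring of $\mathcal G$. Its coinvariants form $D^k(C)$. Hence $H_j(D^k(C))=H_j(\mathcal G)$ for $j\le d_k-2$.

For the presheaf $C$ the map $\mathrm{res}$ is bijective, so $\Phi_k$ is an isomorphism on homology in these degrees. By $(\ast\ast)$,
$$\varinjlim D^k(C)=\varinjlim D^k(\mathbb Z).$$
By Lemma 5.1 this limit is concentrated in degree $0$, where it is torsion-free and divisible. This proves (a).

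The sequence $0\to S^+\to S\to C\to0$ now gives the assertion of (b) for $D^k(S^+)$. The sequence $0\to Q\to P^+\to S^+\to0$ and Lemma 5.2 transfer it to $D^k(P^+)$. $\square$

## 6. Counting, simplicity and finite generation

**6.1 Atoms.** The *counting condition* on $\mathcal G$ is the following.

**(A)** *Given finitely many pieces of $X_\infty$ and an integer $q\ge1$, there is a finite partition of $X$ into clopen* atoms, *each assigned a* type, *such that atoms of equal type are isomorphic. Using the same partition in every layer:*

- *each given piece is a union of atoms;*
- *isomorphic given pieces contain equally many atoms of each type;*
- *all these numbers are divisible by $q$.*

It follows from (A) that isomorphic pieces can be cancelled from isomorphic disjoint unions. It also follows that every piece is a disjoint union of $q$ isomorphic pieces.

**Lemma 6.1.** *Our relation $\mathcal G$ satisfies* (A).

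*Proof.* Iterating (4.1) partitions $X$ into *atoms of level $j$*. Each is canonically isomorphic to $X_\alpha$ for a vertex label $\alpha\in\mathcal A_j$, which we take as its type. As in 5.2, every given piece $U$ is a union of such atoms for large $j$. Its vector of counts is then the image in $D^j_0(\mathbb Z)$ of the function $1_U$, summed over the layers.

By Lemma 5.1 the counts are divisible by $q$ for large $j$. If $U\cong U'$, then $1_U-1_{U'}$ is the boundary of a $1$-chain of $D^0(C)$, because $L_0$ is connected. By $(\ast\ast)$ and Lemma 5.1 this chain is eventually sent to zero, so the counts eventually agree. $\square$

**6.2 The full groups.**

**Proposition 6.2.** *For every nonempty piece $Y\subseteq X_\infty$, the group $G(Y)$ is acyclic, simple and finitely generated.*

*Proof. Comparison.* Let $U,V\subseteq Y$ be pieces with $\nu(U)<\nu(V)$ for all invariant probability measures $\nu$ on $Y$. We claim that $U$ embeds in $V$. Otherwise, on each large level $j$ there is a type of which $U$ contains more atoms than $V$. Count the atoms of this type in subpieces of $Y$, normalize, and take an ultralimit in $j$. By Lemma 6.1 the result is an invariant probability measure, and it satisfies $\nu(U)\ge\nu(V)$. This is a contradiction.

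*Acyclicity.* Li [Li22, Theorems A and B] proves the following for a minimal ample groupoid with comparison and without isolated points. There is a connective spectrum $\mathbb K$ whose homology is the groupoid homology, and the full group has the homology of $\Omega_0^\infty\mathbb K$.

Restriction to $Y$ does not change groupoid homology. So Proposition 5.3(a) shows that $\mathbb K$ is the Eilenberg–MacLane spectrum of a rational vector space. Hence $\Omega^\infty_0\mathbb K$ is contractible.

*Simplicity.* A nontrivial normal subgroup contains an element that moves some nonempty piece $V$ off itself. By the double commutator argument it contains $[G(V),G(V)]$, which equals $G(V)$ by acyclicity.

By minimality the measures of $V$ are bounded away from zero. Partition $Y$ into isomorphic pieces $U_i$ with $2\nu(U_i)<\nu(V)$ for all $\nu$. Given $g\in G(Y)$, condition (A) provides a permutation $f$ of atoms with $fgU_i=U_i$ for all $i$. Thus $g$ is a product of transpositions of atoms and of elements of the groups $G(U_i)$. By comparison and cancellation, each of these is conjugate into $G(V)$.

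*Finite generation.* A groupoid is *expansive* if the products of finitely many compact open bisections and their inverses form a basis of its topology. Nekrashevych [Ne19, Theorem 1.2] proves that the alternating full group of an expansive groupoid with infinite orbits is finitely generated. This is a nontrivial normal subgroup of the full group.

By Lemma 3.2(c), the moves along the edges of $L_0$, restricted to the pieces $X_\alpha$, show that $\mathcal G$ is expansive. To pass to $Y$, cut $X$ into finitely many pieces that embed in $Y$, cut $Y$ into finitely many that embed in $X$, and compose the generators with these embeddings. Simplicity now completes the proof. $\square$

## 7. From the module to the group

In 7.1–7.4 we prove Theorem B. Here $\mathcal G$ is any relation satisfying its hypotheses, and all pieces lie in $X_\infty$.

**7.1 Compact modules.** A $\mathbf G$-module is *smooth* if each of its elements is fixed by the pointwise stabilizer of some piece. The smooth modules form a Grothendieck abelian category. Call such a module $V$ *compact* if all the functors $\mathrm{Ext}^j(V,-)$ of this category commute with filtered colimits.

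Compact modules are finitely generated. If two terms of a short exact sequence are compact, so is the third. By dimension shifting, a module with arbitrarily long partial resolutions by compact modules is compact.

**Lemma 7.1.** *The modules $P(B)$ and $P^+(B)$ are compact. So is every finitely generated abelian group with trivial action.*

*Proof.* It suffices to treat $P(B)$, allowing $P(\emptyset)=\mathbb Z$. Put $U_n=X\times[n]$. The modules $P(B\sqcup U_n\times[i])$, $i\ge1$, with the alternating sums of the maps that forget a copy of $U_n$, form a resolution of $P(B)$. Indeed, any cycle can be coned off by embedding $U_n$ in unused layers.

Apply $\mathrm{Hom}(-,V)$ and take the direct limit over $n$. Since $\mathbf G$ is transitive on the embeddings of a piece $B'$, the group $\mathrm{Hom}(P(B'),V)$ consists of the elements fixed by the pointwise stabilizer of a copy of $B'$. We can choose increasing copies of $B\sqcup U_n\times[i]$ that exhaust $X_\infty$. So each cochain group of the limit complex is naturally isomorphic to $V$.

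The cohomology of the limit complex is therefore a $\delta$-functor of $V$ that commutes with filtered colimits. It is $\mathrm{Hom}(P(B),V)$ in degree $0$, and it vanishes on injectives in positive degrees. Hence it is $\mathrm{Ext}^*(P(B),V)$. $\square$

**7.2 Free algebras on pieces.** Fix a nonempty piece $W$. A piece is *regular of size $m$* if it is isomorphic to $W\times[m]$. Disjoint unions and nested differences of regular pieces are regular. By minimality, every piece lies in a regular one.

Whenever we apply (A), we add to the given pieces $W$, a regular piece containing $X\times\{0\}$, and decompositions of all the regular pieces concerned into copies of $W$. Then a given regular piece of size $m$ contains $m\nu_a$ atoms of type $a$, where all $\nu_a>0$. Any union of atoms with such counts is called *standard*. It is regular.

An *algebra* $A$ consists of the following data. For each nonempty regular piece $B$ there is a non-negatively graded free abelian group $E(B)$. For regular $Y$ we put
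$$A(Y)=\bigoplus_{Y=B_1\sqcup\dots\sqcup B_r}E(B_1)\otimes\dots\otimes E(B_r),$$
where the sum is over unordered partitions, with the usual sign rule. There are products $A(Y)\otimes A(Y')\to A(Y\sqcup Y')$ for disjoint $Y,Y'$. We require a differential $\delta$ that is a derivation, and a multiplicative augmentation $\epsilon:A(Y)\to\mathbb Z$. We call $A(Y)$ *$q$-acyclic* if $\epsilon$ is onto and its kernel has no homology in degrees $\le q$.

The algebra is *equivariant* if it comes with a set of *generators*, each with a degree and a size, such that:

- $E(B)$ has as basis the pairs of a generator, of size $s$ say, and an isomorphism $W\times[s]\to B$;
- $\delta$ and $\epsilon$ commute with isomorphisms of pieces.

For $O\subseteq X_\infty$ put $\Lambda(O)=\bigoplus_{B\subseteq O}E(B)$. Define $\ell:A(Y)\to\Lambda(Y)$ by $\ell(e)=e$ for $e\in E(Y)$ and by
$$\ell(ab)=\epsilon(a)\ell(b)+\epsilon(b)\ell(a).$$
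Setting $\partial e=\ell(\delta e)$ makes $\Lambda(O)$ a complex and $\ell$ a chain map. This *linearization* is functorial in $A$. It is augmented to $C_c(X_\infty,\mathbb Z)$ by $e\mapsto\epsilon(e)1_B$ for $e\in E(B)$.

For $y\in Y$ put $\Lambda(Y,y)=\Lambda(Y)/\Lambda(Y-\{y\})$.

**Lemma 7.2.** *Let $q\ge0$, let $Y$ have size $m$, and suppose that $A(Y')$ is $q$-acyclic for every regular $Y'\subsetneq Y$.*

(a) *The map $A(Y)\to\Lambda(Y,y)$ is an isomorphism on $H_j$ for $j\le q$.*

(b) *If $m\ge q+3$ and $E(Y)=0$, then $A(Y)$ is $q$-acyclic.*

*Proof.* (a) We have $A(Y)=\bigoplus_{y\in B\subseteq Y}E(B)\otimes A(Y-B)$, and the map is $1\otimes\epsilon$. Filter by the size of $B$ and apply the Künneth theorem.

(b) Let $\Pi$ be the poset of regular pieces $Y'$ with $y\in Y'\subsetneq Y$. Consider the double complex of $\Pi$ with coefficients $Y'\mapsto\Lambda(Y',y)$. The part belonging to $E(B)$ is indexed by the subposet $\Pi_{\ge B}$, which has a least element. Since $E(Y)=0$, the total complex has the homology of $\Lambda(Y,y)$. By (a), each $\Lambda(Y',y)$ is $q$-acyclic. So in degrees $\le q$ the total complex also has the homology of $\Pi$.

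It remains to see that $\Pi$ is $(m-3)$-acyclic. By (A), any finite subset of $\Pi$ lies in the subposet of standard pieces for a suitable choice of atoms. That subposet is a Segre product, that is, a rank-by-rank product, of rank-selected Boolean lattices. There is one factor for each type, and each factor has $m-1$ ranks.

Rank-selected Boolean lattices are Cohen–Macaulay. By [BW05, Theorem 1], Segre products of Cohen–Macaulay posets are Cohen–Macaulay, over every field. So the subposet has reduced homology only in degree $m-2$. $\square$

Part (a) holds, with the same proof, for algebras defined only on the standard pieces of one partition into atoms.

**Lemma 7.3.** *Let $A$ be an equivariant algebra with all $A(Y)$ acyclic. Then $\mathbf G$ acts trivially on the homology of the augmented complex $\Lambda(X_\infty)$ in all degrees $\ge0$.*

*Proof.* Let $z$ be a cycle and let $g\in G(U)$ for a piece $U$. Take the basis elements occurring in $z$, and close this set under passing to the factors that occur in $\delta$. The resulting set is finite. Choose atoms for $U$ and the supports of these elements.

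These elements generate a non-equivariant algebra on the standard pieces. Adjoin further basis elements, degree by degree, to obtain an algebra $A'$ with all $A'(Y)$ acyclic. Since all $A(Y)$ are acyclic, we can choose images for the new basis elements so as to obtain a map $A'\to A$. The induced map $\Lambda'\to\Lambda$ does not enlarge supports, and $z$ is the image of a cycle $z'$.

Let $O$ be the union of all but finitely many atoms, and let $b\subseteq O$ be an atom. The quotient $\Lambda'(O)/\Lambda'(O-b)$ is the direct limit of the complexes $\Lambda'(Y,y)$, where $y\in b$ is fixed and $Y$ runs through the standard pieces between $b$ and $O$. By Lemma 7.2(a) its homology is $\mathbb Z$ in degree $0$, detected by the coefficient of $1_b$ in the augmentation.

Augment $\Lambda'(O)$ to the free abelian group on the atoms of $O$. We have just shown that removing an atom from $O$ does not change the homology of this augmented complex. Remove the atoms of $U$ one at a time. Then $z'$, and hence $z$, is homologous to a cycle supported outside $U$. That cycle is fixed by $g$. $\square$

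**7.3 The first obstruction.** We show by induction on $p$ that all the groups $G(Y)$ are of type $FP_p$. The case $p=1$ is a hypothesis. Assume the statement for some $p\ge1$.

Construct an equivariant algebra $\hat A$ as follows. Begin with one generator of degree $0$ and size $1$, with $\epsilon=1$. Suppose that the generators of degree $\le q$ have been chosen and that all $\hat A(Y)$ are $(q-1)$-acyclic. Adjoin generators of degree $q+1$ that kill the reduced $H_q$ for the sizes $\le q+2$. By Lemma 7.2(b) and induction on the size, all $\hat A(Y)$ become $q$-acyclic. Thus generators of degree $j$ have size at most $j+1$.

For an equivariant algebra with finitely many generators, each chain group on $Y$ is a finite sum of $G(Y)$-modules induced from sign characters of finite groups. This follows from cancellation. Such modules are of type $FP_\infty$. Since $G(Y)$ is of type $FP_p$, the homology to be killed is finitely generated as long as $q<p$. So we may assume that there are only finitely many generators of degree $\le p$.

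Let $A\subseteq\hat A$ be the subalgebra they generate, and put $V(Y)=H_p(A(Y))$. The complex $A(Y)$ is $(p-1)$-acyclic. Hence:

> If $V(Y)$ is finitely generated over $\mathbb ZG(Y)$, then $G(Y)$ is of type $FP_{p+1}$.

Let $\Lambda$ be the linearization of $\hat A$. We claim that
$$V(Y)\cong\Lambda_{p+1}(Y)/\partial\Lambda_{p+2}(Y). \tag{7.1}$$
Indeed, $V(Y)=H_{p+1}(\hat A(Y)/A(Y))$. In degree $p+1$ this quotient complex is the sum of the groups $E_{p+1}(B)\otimes A_0(Y-B)$. Since $2(p+1)>p+2$, in degree $p+2$ it is the sum of the groups $E_{p+1}(B)\otimes A_1(Y-B)$ and $E_{p+2}(B)\otimes A_0(Y-B)$. The boundaries from the first kind reduce $A_0(Y-B)$ to $\mathbb Z$. Those from the second kind then give the image of $\partial$.

**Lemma 7.4.** *The $\mathbf G$-module $V_\infty=\Lambda_{p+1}(X_\infty)/\partial\Lambda_{p+2}(X_\infty)$ is finitely generated.*

*Proof.* Write $Z_j$ and $B_j$ for the cycles and boundaries of the augmented complex $\Lambda(X_\infty)$. The image $B_{-1}$ of the augmentation is generated by the characteristic functions of regular pieces. It contains $C^+$, with a cyclic quotient on which $\mathbf G$ acts trivially. So $B_{-1}$ is compact.

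For $j\le p$, the module $\Lambda_j(X_\infty)$ is a finite sum of modules $P(W\times[s])$, hence compact. If $B_{j-1}$ is compact, then so is $Z_j$. The module $Z_j/B_j$ is then finitely generated, and it has trivial action by Lemma 7.3. So it is compact, and therefore $B_j$ is compact. By induction, $B_p$ is finitely generated.

Now $V_\infty$ is an extension of $B_p$ by the trivial module $Z_{p+1}/B_{p+1}$. Hence some finitely generated submodule of $V_\infty$ has a quotient with trivial action. It remains to show that the coinvariants $(V_\infty)_{\mathbf G}$ are finitely generated.

By (7.1) they are a quotient of $V(Y)_{G(Y)}$ for $Y$ of size $p+2$. Since $H_{p+1}(G(Y))=0$, the hyperhomology spectral sequence embeds $V(Y)_{G(Y)}$ in $H_p(G(Y);A(Y))$. This group is finitely generated, because the chain groups of $A(Y)$ are of type $FP_\infty$. $\square$

**7.4 Descent to a fixed piece.** By Lemma 7.4, finitely many generators of degree $p+1$ span a part $\Lambda^\circ$ of $\Lambda_{p+1}$ with
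$$\Lambda_{p+1}(Y)=\Lambda^\circ(Y)+\partial\Lambda_{p+2}(Y) \tag{7.2}$$
for $Y=X_\infty$. We show that (7.2) also holds for regular $Y$ of size $m\ge2p+5$.

We use the theorem of Church and Ellenberg [CE17, Corollary F] on FI-modules over $\mathbb Z$, that is, functors from finite sets and injections to abelian groups. Suppose that $\mathsf M$ is generated in degrees $\le s$ and has injective transition maps, and that $\mathsf M'\subseteq\mathsf M$ is generated in degrees $\le t$. Then the transition maps of $\mathsf M/\mathsf M'$ are injective from degree $s+t$ on.

Let $e\in\Lambda_{p+1}(Y)$. Write $e$ as an integer combination of elements $r_i$, each of which is a basis element of $\Lambda^\circ(X_\infty)$ or the boundary of a basis element of $\Lambda_{p+2}(X_\infty)$. Then $r_i\in\Lambda_{p+1}(Y_i)$ for a regular piece $Y_i$ of size at most $p+3$. Choose atoms for $Y$, the $Y_i$, and the supports of all basis elements involved. Identify each atom with a fixed model of its type.

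For a finite set $T$ of atoms, let $\mathsf M(T)$ be spanned by the basis elements of degree $p+1$ whose support is a standard piece made of atoms of $T$. Let $\mathsf M'(T)\subseteq\mathsf M(T)$ be spanned by the images of the $r_i$ under the type-preserving injections of the atoms of $Y_i$ into $T$. Then $e\in\mathsf M(Y)$, and $e\in\mathsf M'(T)$ for some $T$ containing the atoms of $Y$.

Fix a type $a$, and fix the atoms of $T$ of all other types. As functors of the set of atoms of type $a$, the groups $\mathsf M$ and $\mathsf M'$ are FI-modules generated in degrees at most $(p+2)\nu_a$ and $(p+3)\nu_a$. The transition maps of $\mathsf M$ are injective. The piece $Y$ contains $m\nu_a\ge(2p+5)\nu_a$ atoms of type $a$. So we may remove from $T$ all atoms of type $a$ outside $Y$, and still have $e\in\mathsf M'(T)$. Doing this for each type in turn gives $e\in\mathsf M'(Y)$, which proves (7.2).

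By cancellation, $\Lambda^\circ(Y)$ is a finite sum of transitive permutation modules of $G(Y)$. By (7.1) and (7.2), $V(Y)$ is finitely generated. So $G(Y)$ is of type $FP_{p+1}$.

The bound $2p+5$ does not depend on $W$. By (A), every nonempty piece is regular of size $2p+5$ for a suitable $W$. This completes the induction and proves Theorem B. $\square$

**7.5 The conclusion.** *Proof of Theorem A.* Choose the $R_k$ as in Theorem 4.2, so that $G=G(X)$ is amenable. By Proposition 6.2, $G$ is simple, and all the groups $G(Y)$ are acyclic and finitely generated. Condition (A) holds by Lemma 6.1. In particular $X$ is a disjoint union of $q$ isomorphic pieces for every $q$. So $G$ contains every finite symmetric group and is infinite.

Since $d_k\to\infty$, Proposition 5.3(b) gives arbitrarily long partial resolutions of $C^+$ by finite sums of modules $P^+(X_\alpha)$. By Lemma 7.1, $C^+$ is compact. Theorem B now shows that $G$ is of type $FP_\infty$. $\square$
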